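# Expanders in the rank metric

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** For a field $\mathbb F$, the *rank metric* on $M_n(\mathbb F)$ is $\operatorname{rk}(P-Q)$. For a non-archimedean local field $F$, let $\mathcal B_n(F)$ be the Bruhat–Tits building of $PGL_n(F)$ with its CAT(0) metric. This paper settles whether these spaces contain expanders when $n$ is allowed to grow.

Expanders do not embed coarsely in Hadamard manifolds, even of unbounded dimension ([W], [G]). They do not embed coarsely in $\mathcal B_n(\mathbb Q_p)$ when $n$ is bounded ([IKN]; see also [IN], [NS]). Kondo [K] found CAT(0) spaces that contain expanders, but these are cones built from the expanders themselves. The Poincaré inequalities of [IKN] and [NS] deteriorate with the dimension, which leaves open the case of the classical buildings of unbounded rank. We prove the following.

(a) *For each prime $p$ there are a constant $C$, a sequence of $3$-regular expanders $Z_i$, and maps $z\mapsto P_z$ from $Z_i$ to $M_{n_i}(\mathbb F_p)$, with $n_i\le C\log|Z_i|$, such that for all $z,z'$*
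$$C^{-1}d(z,z')\le \operatorname{rk}(P_z-P_{z'})\le C\,d(z,z').$$

(b) *If $F$ has residue characteristic $p$, the same graphs embed in the buildings $\mathcal B_n(F)$, with $n=O(\log|Z_i|)$, so that distances become comparable to $\sqrt d$. In particular they embed coarsely.*

The size of the matrices in (a) is optimal up to a constant. Nothing of this kind happens in characteristic zero, so we obtain:

(c) *The rank metrics over $\mathbb F$ coarsely contain a sequence of expanders if and only if $\mathbb F$ has positive characteristic.*

**0.2.** Section 1 reduces (a) and (b) to a problem about subspaces of a vector space. Section 2 recalls the Ramanujan graphs attached to a quaternion algebra over $\mathbb F_q(t)$.

In Section 3 we attach a subspace to each vertex of such a graph. It is the space of sections of a vector bundle, reduced modulo a prime of large degree. The main point (3.5) is that two of these subspaces can meet only when an element of the quaternion algebra identifies the two bundles generically. The distance between nearby subspaces is then a sum of local terms. The term at infinity is a distance in the graph. The other terms come from Hecke modifications at finite places, and they are the only obstacle to a bi-Lipschitz embedding. Ramifying the algebra at all places of small degree already gives a coarse embedding of Ramanujan graphs (3.8).

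In Section 4 we remove the obstacle by adding shortcuts to the square of the graph. They are sparse enough, and shaped in such a way, that bounded degree and expansion survive. Section 5 proves (a) and (b), and Section 6 treats characteristic zero.

**0.3.** The graphs of Section 2 are of the kind introduced by Morgenstern [M], following [LPS]. Riemann–Roch spaces of divisors were used by J. P. Hansen [H] to produce subspaces with controlled intersections. The argument of Section 6 is that of [W] and [G], followed by a passage to the limit; our contribution is the case of positive characteristic.

For buildings, the question answered here is the one left by the bounded-rank hypothesis of [IKN]. We do not know a source that poses it for the rank metric. We also do not know whether the graphs in (a) can be taken to be Ramanujan, or whether the rank metrics in two different positive characteristics embed coarsely in one another.

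## Contents

1. Subspaces, matrices and buildings.
2. The graphs $X$.
3. The subspaces $A_x$.
4. Shortcuts.
5. The embedding theorem.
6. Characteristic zero.

## 1. Subspaces, matrices and buildings

**1.1.** For subspaces $A,B$ of a finite-dimensional vector space $V$, put
$$\rho(A,B)=\dim A+\dim B-2\dim(A\cap B).$$
This is the path metric of the graph in which two subspaces are adjacent when one is a hyperplane in the other. It is additive for direct sums:
$$\rho(A\oplus A',B\oplus B')=\rho(A,B)+\rho(A',B').$$
It does not change when we extend scalars or enlarge $V$.

**1.2.** Apart from trees, our graphs are finite and connected. The path metric is denoted by $d$. For a set $U$ of vertices, $\partial U$ is the set of edges joining $U$ to its complement $U^c$. The *expansion* $h$ of a graph is the minimum of $|\partial U|/\min(|U|,|U^c|)$. A *sequence of expanders* is a sequence of regular graphs of fixed degree whose sizes tend to infinity and whose expansions are bounded away from $0$.

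We use two standard facts (see [HLW]). Let $X$ be $\Delta$-regular, with second largest adjacency eigenvalue $\mu$.

(a) $h\ge(\Delta-\mu)/2$ and $\Delta-\mu\ge h^2/2\Delta$.

(b) $\operatorname{diam}X\le C\log|X|$, where $C$ depends only on $\Delta$ and a positive lower bound for $h$.

Maps $\phi_i:X_i\to Y_i$ between metric spaces form a *coarse embedding* if there are nondecreasing functions $\omega_\pm$, independent of $i$, with $\omega_-(s)\to\infty$ as $s\to\infty$, and
$$\omega_-(d(x,y))\le d(\phi_ix,\phi_iy)\le\omega_+(d(x,y)).$$

**Lemma 1.3.** *One can attach to each subspace $A\subset V$ an endomorphism $P_A$ of $V$ so that*
$$\tfrac12\rho(A,B)\le\operatorname{rk}(P_A-P_B)\le\rho(A,B).$$

Fix a basis $e_1,\dots,e_n$. Let $J(A)$ be the set of those $i$ for which some vector of $A$ has its last nonzero coordinate in position $i$. The span $C_A$ of the $e_i$ with $i\notin J(A)$ is a complement to $A$. Let $P_A$ be the projection onto $A$ along $C_A$.

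If $A\subset A'$, then $C_{A'}\subset C_A$, so $P_A-P_{A'}$ vanishes on $A\oplus C_{A'}$. Its rank is therefore at most $\dim A'-\dim A$. Applying this to $A\cap B\subset A$ and to $A\cap B\subset B$ gives the upper bound.

The composite of $P_A-P_B$ with $V\to V/B$ has rank $\dim A-\dim(A\cap B)$. The same holds with $A$ and $B$ exchanged, and the lower bound follows. ∎

We normalize the metric of $\mathcal B_n(F)$ so that an apartment is the Euclidean space $\mathbb R^n/\mathbb R(1,\dots,1)$, with the image of $\mathbb Z^n$ as its set of vertices.

**Lemma 1.4.** *Let $V$ be defined over a subfield of the residue field of $F$, and let $n=2\dim V$. One can attach to each subspace $A\subset V$ a vertex $\Lambda_A$ of $\mathcal B_n(F)$ so that*
$$\tfrac12\rho(A,B)\le d(\Lambda_A,\Lambda_B)^2\le\rho(A,B).$$

Let $\Lambda\subset F^n$ be a lattice and $\pi$ a uniformizer. After extending scalars, embed $V$ in $\Lambda/\pi\Lambda$. Let $\Lambda_A$ be the class of the inverse image of $A$ in $\Lambda$.

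Choose a basis of $\Lambda/\pi\Lambda$ adapted to both $A$ and $B$, and lift it to $\Lambda$. In the corresponding apartment, $\Lambda_A-\Lambda_B$ is a vector with $a$ entries $1$, $b$ entries $-1$, and all other entries $0$. Here $a+b=\rho(A,B)\le n/2$. Its squared length is $a+b-(a-b)^2/n$, which lies between $(a+b)/2$ and $a+b$. ∎

## 2. The graphs $X$

**2.1.** Fix a prime power $q$ and an integer $r\ge0$. Put
$$K=\mathbb F_q(t),\qquad R=\mathbb F_q[t],\qquad K_\infty=\mathbb F_q((t^{-1})),\qquad \mathfrak o=\mathbb F_q[[t^{-1}]].$$
Choose a nonempty finite set $S$ of finite places of $K$, of even cardinality, which contains every finite place of degree at most $r$.

Let $D$ be the quaternion algebra over $K$ ramified exactly at $S$, and let $O$ be a maximal $R$-order in $D$. We refer to [V] for their basic properties. The algebra $D$ is a division algebra. Its standard involution $a\mapsto\bar a$ preserves $O$, and $\operatorname{nrd}a=\bar aa$, $\operatorname{trd}a=a+\bar a$. For $v\in S$, the completion $O_v$ consists of all elements of $D_v$ with integral reduced norm.

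Identify $D_\infty$ with $\operatorname{End}(K_\infty^2)$. Put $L_0=\mathfrak o^2$ and $O_\infty=\operatorname{End}(L_0)$. The involution preserves $O_\infty$.

**2.2.** For a lattice $L=gL_0$ in $K_\infty^2$, let $\nu(L)$ be the valuation of $\det g$. Each homothety class contains exactly one lattice with $\nu(L)\in\{0,1\}$. We take these lattices as the vertices of the Bruhat–Tits tree $T$, which is $(q+1)$-regular [S]. For $L,L'\in T$,

(a) $\qquad d(L,L')=\dim L/(L\cap L')+\dim L'/(L\cap L')$.

Here and below, dimensions are over $\mathbb F_q$. To check (a), note that the relative elementary divisors $t^a,t^b$ satisfy $|a+b|\le1$. Hence $ab\le0$ and $|a-b|=|a|+|b|$.

Let $\Gamma=\{\gamma\in O;\ \operatorname{nrd}\gamma=1\}$. It acts on $T$ and preserves $\nu$. Since $D$ is a division algebra, $\Gamma$ has finitely many orbits of vertices.

**2.3.** Let $k$ be a large integer and put $m=2k+1$. We require that
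$$k>r,\qquad k\ge22,\qquad m>\deg v\ \ (v\in S),\qquad q^m\ge|\Gamma\backslash T|.$$
One more lower bound on $k$ is imposed in 3.1. Choose a monic irreducible $f\in R$ of degree $m$, and put
$$\Gamma(f)=\Gamma\cap(1+fO),\qquad X=\Gamma(f)\backslash T,\qquad N=|X|.$$

**Lemma 2.4.** *$X$ is a $(q+1)$-regular bipartite graph of girth at least $4m$, and $q^m\le N\le q^{5m}$.*

Let $\gamma=1+fb\in\Gamma(f)$ with $b\ne0$. From $\operatorname{nrd}\gamma=1$ we get $\operatorname{trd}b=-f\operatorname{nrd}b$. Thus $\operatorname{trd}\gamma=2-f^2\operatorname{nrd}b$ has degree at least $2m$.

If $d(L,\gamma L)=2j$, then $\gamma L\subset t^jL$, so $\deg\operatorname{trd}\gamma\le j$. Hence $\gamma$ moves every vertex by at least $4m$. This gives the assertions on the degree and the girth, and shows that a ball of radius $m$ in $T$ injects into $X$. The function $\nu$ gives the bipartition. Finally,
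$$N\le|O/fO|\cdot|\Gamma\backslash T|\le q^{5m}.\qquad∎$$

**Proposition 2.5.** *$X$ is a Ramanujan graph: every eigenvalue other than $\pm(q+1)$ has absolute value at most $2\sqrt q$.*

This is known (compare [M]); we recall the reason. Put $\mathcal U=(1+fO_f)\times\prod_{v\ne f,\infty}O_v^*$. An element of $D^*\cap\mathcal U$ has reduced norm in $\mathbb F_q^*$ and congruent to $1$ modulo $f$. So $D^*\cap\mathcal U=\Gamma(f)$. It follows that $X$ is a connected component of the finite double coset space
$$D^*\backslash D^*(\mathbb A)/\,\mathcal U\,K_\infty^*\,GL_2(\mathfrak o),$$
with the adjacency operator given by the Hecke operator at $\infty$.

One-dimensional automorphic representations contribute the eigenvalues $\pm(q+1)$. Any other automorphic representation of $D^*(\mathbb A)$ has the same component at $\infty$ as a cuspidal representation of $GL_2(\mathbb A)$, by [JL]. By Drinfeld's theorem [D], the unramified components of a unitary cuspidal representation of $GL_2(\mathbb A)$ are tempered. The corresponding eigenvalues therefore lie in $[-2\sqrt q,2\sqrt q]$. ∎

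## 3. The subspaces $A_x$

**3.1.** A *system* is a family $\mathcal M=(M_v)$, indexed by all places of $K$, such that $M_v$ is a full lattice in $D_v$, $M_vO_v=M_v$, and $M_v=O_v$ for almost all $v$.

A system defines a vector bundle of rank $4$ on $\mathbb P^1$, with space of sections
$$H^0(\mathcal M)=\{a\in D;\ a\in M_v\text{ for all }v\}.$$
We write $h^0(\mathcal M)$ for the dimension of this space and $\chi(\mathcal M)$ for the Euler characteristic. The intersection of two systems is a system. If $\gamma\in D^*$, then $\gamma\mathcal M$ is a system whose bundle is isomorphic to that of $\mathcal M$.

For $\mathcal N\subset\mathcal M$, put
$$[\mathcal M:\mathcal N]=\sum_v\dim M_v/N_v=\chi(\mathcal M)-\chi(\mathcal N).$$
For any two systems, put
$$\delta(\mathcal M,\mathcal M')=[\mathcal M:\mathcal M\cap\mathcal M']+[\mathcal M':\mathcal M\cap\mathcal M'].$$
This is a sum of local terms. The term at $v$ is a multiple of $\deg v$, and it vanishes exactly when $M_v=M'_v$.

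Let $\mathcal O=(O_v)$ and $\kappa=|\chi(\mathcal O)|$. The integer $\kappa$ does not depend on $k$. From now on we assume that $k\ge\kappa+3$.

**Lemma 3.2.** *If $\chi(\mathcal M)>\kappa$, then $h^0(\mathcal M)=\chi(\mathcal M)$. If $\chi(\mathcal M)\le\kappa$, then $h^0(\mathcal M)\le\kappa+4$.*

Suppose that $H^1(\mathcal M)\ne0$. Then the Serre dual $\mathcal M^\vee\otimes\omega$ has a nonzero section $s$. This bundle is a left $\mathcal O$-module. The map $\mathcal O\to\mathcal M^\vee\otimes\omega$, $a\mapsto as$, is injective because $D$ is a division algebra. Both bundles have rank $4$, so
$$\chi(\mathcal O)\le\chi(\mathcal M^\vee\otimes\omega)=-\chi(\mathcal M).$$
Thus $\chi(\mathcal M)\le\kappa$, which proves the first assertion.

For the second, replace $M_\infty$ by $t^jM_\infty$, with $j>0$ chosen so that $\kappa<\chi(\mathcal M)+4j\le\kappa+4$. Then apply the first assertion to this larger system. ∎

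**3.3.** For $L\in T$, let $\mathcal M_L$ be the system with component $O_v$ at every finite place and
$$\{a\in D_\infty;\ aL_0\subset t^kL\}$$
at $\infty$. Put $H_L=H^0(\mathcal M_L)\subset O$. We have $\chi(\mathcal M_L)=\chi(\mathcal O)+4k-2\nu(L)$. By 3.2,

(a) $\qquad\dim H_L=\chi(\mathcal M_L)\ge4k-\kappa-2$.

By 2.2(a),

(b) $\qquad\delta(\mathcal M_L,\mathcal M_{L'})=2d(L,L')$.

The next lemma says that the products $\bar ab$ with $a,b\in H_L$ lie in a set which does not depend on $L$ and on which reduction modulo $f$ is injective.

**Lemma 3.4.** (a) *If $a,b\in H_L$, then $\bar ab\in O\cap t^{2k}O_\infty$.*

(b) *$fO\cap t^{2k}O_\infty=0$.*

(c) *Every nonzero $a\in H_L$ is a unit of $O_f$.*

Write $L=gL_0$, $a=t^kgu$ and $b=t^kgu'$ with $u,u'\in O_\infty$. Then $\bar ab=t^{2k}\det(g)\,\bar uu'$. Since $\det g\in\mathfrak o$, this proves (a).

Let $fb\in t^{2k}O_\infty$ with $b\in O$. As $\deg f=2k+1$, we have $b\in t^{-1}O_\infty$. So the polynomial $\operatorname{nrd}b$ vanishes at $\infty$, and $b=0$. This proves (b).

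By (a), $\operatorname{nrd}a$ is a nonzero polynomial of degree at most $2k$, so it is prime to $f$. This proves (c). ∎

Let $V=O/fO$, a vector space of dimension $4m$. Let $A_L$ be the image of $H_L$ in $V$. By 3.4(c), the map $H_L\to A_L$ is an isomorphism.

If $\gamma\in\Gamma(f)$, then $H_{\gamma L}=\gamma H_L$, and $\gamma$ acts trivially on $V$. So $A_L$ depends only on the image $x$ of $L$ in $X$, and we also denote it by $A_x$. We abbreviate $\rho(A_x,A_y)$ to $\rho(x,y)$.

**Proposition 3.5.** *Let $a\in H_L$ and $a'\in H_{L'}$ be nonzero and congruent modulo $fO$. Put $\gamma=a'a^{-1}$. Then $\operatorname{nrd}\gamma=1$, $\gamma\in1+fO_f$, and reduction modulo $f$ is an isomorphism*
$$H^0(\mathcal M_L\cap\gamma^{-1}\mathcal M_{L'})\ \xrightarrow{\ \sim\ }\ A_L\cap A_{L'}.$$

Let $b\in H_L$ and $b'\in H_{L'}$ be congruent modulo $fO$. By 3.4(a), the difference $\bar ab-\bar a'b'$ lies in $fO\cap t^{2k}O_\infty$. By 3.4(b),
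$$\bar ab=\bar a'b'.$$
Taking $b=a$ and $b'=a'$ gives $\operatorname{nrd}a=\operatorname{nrd}a'$. So $\operatorname{nrd}\gamma=1$, and for every congruent pair $b,b'$ we have
$$\gamma b=\frac{a'\bar ab}{\operatorname{nrd}a}=\frac{a'\bar a'b'}{\operatorname{nrd}a'}=b'.$$
Thus every element of $A_L\cap A_{L'}$ comes from $H^0(\mathcal M_L\cap\gamma^{-1}\mathcal M_{L'})$.

By 3.4(c), $\gamma-1=(a'-a)a^{-1}\in fO_f$. So if $b\in H_L$ and $\gamma b\in H_{L'}$, then $\gamma b-b\in O\cap fO_f=fO$. The image of $b$ therefore lies in $A_L\cap A_{L'}$. Injectivity holds because $H_L\to V$ is injective. ∎

**Lemma 3.6.** *Suppose that $\rho(A_L,A_{L'})<2k$. Then there is $\gamma\in D\cap(1+fO_f)$ with $\operatorname{nrd}\gamma=1$ such that*
$$\rho(A_L,A_{L'})=\delta(\mathcal M_L,\gamma^{-1}\mathcal M_{L'}).$$

By 3.3(a), $\dim A_L\ge2k$, so $A_L\cap A_{L'}\ne0$. Take $\gamma$ as in 3.5 and put $\mathcal N=\mathcal M_L\cap\gamma^{-1}\mathcal M_{L'}$. Then
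$$\rho(A_L,A_{L'})=\big(\chi(\mathcal M_L)-h^0(\mathcal N)\big)+\big(\chi(\mathcal M_{L'})-h^0(\mathcal N)\big),$$
and both summands are nonnegative.

If $\chi(\mathcal N)\le\kappa$, then by 3.2 and 3.3(a) the first summand is at least $4k-2\kappa-6\ge2k$. This contradicts our hypothesis. Hence $h^0(\mathcal N)=\chi(\mathcal N)$, and the formula follows. ∎

**Theorem 3.7.** *For $x,y\in X$ the following hold.*

(a) *$\rho(x,y)\le2d(x,y)$, with equality if $d(x,y)\le k$.*

(b) *If $\rho(x,y)\le r$, then $\rho(x,y)=2d(x,y)$.*

(c) *For each integer $c$ with $0\le c<2k$, at most $q^{9c}$ vertices $y$ satisfy $\rho(x,y)\le c$. In particular $x\mapsto A_x$ is injective.*

*Proof of (a).* Suppose that $d(x,y)\le k$. Choose lifts $L,L'$ with $d(L,L')=d(x,y)$, and put $\mathcal N=\mathcal M_L\cap\mathcal M_{L'}$. By 3.3,
$$\chi(\mathcal N)\ge2k-\kappa-2>\kappa.$$
So $h^0(\mathcal N)=\chi(\mathcal N)>0$. We may apply 3.5 with $a=a'$ a nonzero section of $\mathcal N$, so that $\gamma=1$. This gives
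$$\rho(x,y)=\delta(\mathcal M_L,\mathcal M_{L'})=2d(x,y).$$
The inequality for arbitrary $x,y$ follows from the triangle inequality.

*Proof of (b).* Choose lifts $L,L'$ and take $\gamma$ as in 3.6. For $v\in S$, the element $\gamma$ is a unit of $O_v$, because its reduced norm is $1$.

Let $v\notin S$ be finite. Then $\deg v>r$, while the local term of $\delta$ at $v$ is a multiple of $\deg v$ and is at most $r$. So this term vanishes, and again $\gamma\in O_v^*$.

Hence $\gamma\in\Gamma(f)$, and
$$\rho(x,y)=2d(L,\gamma^{-1}L')\ge2d(x,y).$$
Equality follows from (a).

*Proof of (c).* Fix a lift $L$ of $x$. For each $y$ with $\rho(x,y)\le c$, Lemma 3.6 provides a system $\mathcal M'=\gamma^{-1}\mathcal M_{L'}$ with $\delta(\mathcal M_L,\mathcal M')\le c$.

This system determines $y$. Indeed, suppose that $\gamma_1^{-1}\mathcal M_{L_1}=\gamma_2^{-1}\mathcal M_{L_2}$, and put $\eta=\gamma_2\gamma_1^{-1}$. Comparison at the finite places shows that $\eta\in\Gamma(f)$. Comparison at $\infty$ shows that $\eta L_1=L_2$.

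It remains to count the bundles $\mathcal M'$. Each is reached from $\mathcal M_L$ by a sequence of elementary modifications, first down to $\mathcal M_L\cap\mathcal M'$ and then up, at places whose degrees add up to at most $c$. A modification of degree $e$ is specified by

- a direction (two choices),
- a place of degree $e$ (at most $q^{e+1}$ choices),
- a hyperplane or a line in the fibre (fewer than $q^{4e}$ choices).

So there are at most $q^{7e}$ modifications of degree $e$. An integer $j\ge1$ has $2^{j-1}$ compositions. The number of sequences is therefore at most
$$1+\sum_{j=1}^c2^{j-1}q^{7j}\le q^{9c}.\qquad∎$$

**Corollary 3.8.** *For each prime power $q$, some sequence of $(q+1)$-regular Ramanujan graphs embeds coarsely in the rank metrics over $\mathbb F_q$.*

For each $r$, choose one graph $X_r$ as above. By 3.7(a), 3.7(b) and 1.3,
$$\min(d(x,y),r/2)\le\operatorname{rk}(P_{A_x}-P_{A_y})\le2d(x,y)\qquad(x,y\in X_r).$$
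Each $X_r$ has finite diameter, so large distances occur only for large $r$. The lower bound thus tends to infinity with $d(x,y)$, uniformly in $r$. ∎

## 4. Shortcuts

**4.1.** In Sections 4 and 5 we take $r=0$, fix $q,S,D,O$, and let $k$ grow. The constants $C_1,C_2,\dots$ depend only on $q$. By 1.2, 2.4 and 2.5,

(a) $\qquad\operatorname{diam}X\le C_1k$.

Put $c_i=50^i$, and let $I\ge0$ be the largest integer with $22c_I\le k$. Then

(b) $\qquad c_I>k/1100$.

For $0\le i\le I$ and $z\in X$, let $S_i(z)$ be the sphere of radius $11c_i$ around $z$. We call $i$ its *scale*.

**Lemma 4.2.** *There are subsets $\Sigma_0,\dots,\Sigma_I$ of $X$ with the following properties.*

(a) *If $z\in\Sigma_i$, $z'\in\Sigma_{i'}$, $i\le i'$ and $(i,z)\ne(i',z')$, then $d(S_i(z),S_{i'}(z'))\ge c_i$. In particular these spheres are pairwise disjoint.*

(b) *For each $i$, every vertex of $X$ is within distance $47c_i$ of $\Sigma_i$.*

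We use descending induction on $i$. Call a vertex *admissible* if it is at distance at least $12c_i$ from every chosen sphere of scale greater than $i$. Let $\Sigma_i$ be a maximal set of admissible vertices at mutual distances at least $23c_i$. Then (a) holds for the new spheres.

For (b), it suffices to find an admissible vertex within distance $24c_i$ of any given $x$. Suppose that $x$ is not admissible. Then $x$ is at distance less than $12c_i$ from a chosen sphere $S_{i'}(z')$ with $i'>i$.

Move $24c_i$ steps from $x$ along a geodesic towards $z'$, and call the resulting vertex $x'$. We have $d(x',z')<11c_{i'}-12c_i$, so $x'$ is at distance at least $12c_i$ from $S_{i'}(z')$. It is also within $36c_i$ of that sphere. By (a), its distance from every other chosen sphere of scale greater than $i$ is at least
$$c_{i+1}-36c_i\ge12c_i.$$
So $x'$ is admissible. ∎

**4.3.** Let $E_i$ be the graph on the vertex set of $X$ in which distinct $x,y$ are joined when $\rho(x,y)\le c_i$. By 3.7(c), its degrees are less than $q^{9c_i}$. Colour its edges with at most $2q^{9c_i}\le q^{10c_i}$ colours, so that edges with a common endpoint get different colours.

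Let $z\in\Sigma_i$. The girth of $X$ exceeds $44c_i$. So the ball of radius $11c_i$ around $z$ is a tree, and its own path metric agrees with that of $X$. We root it at $z$.

At least $q^{10c_i}$ vertices lie at distance $10c_i$ from $z$. Assign distinct such vertices to the colours of $E_i$. For a colour $\tau$, let $\Theta(i,z,\tau)$ be the subtree formed by the vertex assigned to $\tau$ and its descendants in the ball.

This is a complete $q$-ary tree with leaves on $S_i(z)$. Its leaves have *height* $0$ and its root has height $c_i$. By 4.2(a):

(a) *each vertex of $X$ is a leaf of at most one of the trees $\Theta(i,z,\tau)$.*

**4.4.** Let $B=X\times X$ be the Cartesian product graph. We enlarge it by attaching *bridges*.

Let $0\le i\le I$, let $z\in\Sigma_i$, and let $\{x,y\}$ be an edge of $E_i$ of colour $\tau$. Take two copies of $\Theta(i,z,\tau)$, called the *$x$-side* and the *$y$-side*, and identify their roots. For each leaf $u$, identify its copy on the $x$-side with $(x,u)\in B$, and its copy on the $y$-side with $(y,u)\in B$.

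We attach one bridge for each choice of $i$, $z$ and $\{x,y\}$. We also attach the *mirror bridges*, defined in the same way with the two factors of $B$ exchanged. Let $Z$ be the resulting graph.

By 4.3(a) and the choice of the colouring, a vertex of $B$ is a leaf of at most one bridge and at most one mirror bridge. So, with the notions of parent and child inherited from the trees:

(a) *a vertex of $B$ has at most two parents; a vertex of $Z-B$ has at most one parent and at least $q$ children.*

All degrees in $Z$ lie between $3$ and $2q+4$. There are at most $2N^2$ bridges, mirror bridges included.

**Lemma 4.5.** *We have $N^2\le|Z|\le3N^2$. The expansion of $Z$ is at least a positive constant depending only on $q$.*

Let $U$ be a set of vertices of $Z$. Count the edges from a vertex of $U-B$ to one of its children. Each such edge either ends in $U$ or belongs to $\partial U$. By 4.4(a),
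$$q\,|U-B|\le|U-B|+2|U\cap B|+|\partial U|.$$
Since $q\ge2$, this gives
$$|U|\le3|U\cap B|+|\partial U|.$$
Taking $U=Z$ gives the bound on $|Z|$.

By 2.5, the second largest eigenvalue of the $2(q+1)$-regular graph $B$ is at most $q+1+2\sqrt q$. By 1.2(a), its expansion is at least $h_0=(q+1-2\sqrt q)/2$.

Replacing $U$ by its complement if necessary, assume that $|U\cap B|\le|B|/2$. Then $|U\cap B|\le|\partial U|/h_0$, so
$$|U|\le(1+3/h_0)\,|\partial U|.\qquad∎$$

**Lemma 4.6.** *For $(x,u),(y,u')\in B$ we have*
$$d_Z\big((x,u),(y,u')\big)\le C_2\big(\rho(x,y)+\rho(u,u')\big).$$

By symmetry and the triangle inequality, we may assume that $u=u'$ and $x\ne y$. Then $\rho(x,y)\ge1$.

If $\rho(x,y)>c_I$, then 4.1(a) and 4.1(b) give $d(x,y)\le1100\,C_1\rho(x,y)$, and a path inside $B$ suffices.

Otherwise, let $i$ be the least index with $\rho(x,y)\le c_i$. Then $c_i\le50\rho(x,y)$, and $\{x,y\}$ is an edge of $E_i$, say of colour $\tau$. Choose $z\in\Sigma_i$ within $47c_i$ of $u$, and a leaf $w$ of $\Theta(i,z,\tau)$. We have $d(u,w)\le58c_i$.

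Go from $(x,u)$ to $(x,w)$ inside $B$, cross the bridge to $(y,w)$ in $2c_i$ steps, and go on to $(y,u)$. This path has length at most $118c_i\le5900\,\rho(x,y)$. ∎

## 5. The embedding theorem

**5.1.** Let $W$ be a plane over the field with $q^{10m+1}$ elements, regarded as a vector space over $\mathbb F_q$. It has more than $2N^2$ lines over the large field. So we can attach to the bridges $\beta$ subspaces $W_\beta\subset W$ of dimension $10m+1$, any two of which meet in $0$.

We define a map $\Phi$ from the vertices of $Z$ to the subspaces of $V\oplus V\oplus W$. This space has dimension $28m+2$. On $B$ we put
$$\Phi(x,u)=A_x\oplus A_u\oplus0.$$

Let $\beta$ be the bridge given by $i$, $z$ and $\{x,y\}$, and write $c=c_i$. Since $\rho(x,y)\le c$, there are subspaces
$$A_x=Q_0,\ Q_1,\ \dots,\ Q_{2c}=A_y$$
of $V$ with $\rho(Q_j,Q_{j+1})\le1$. Choose linearly independent vectors $e_1,\dots,e_c\in W_\beta$. Let $u$ be a vertex of height $j$ in the tree underlying $\beta$. We send its two copies to
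$$Q_j\oplus A_u\oplus\langle e_1,\dots,e_j\rangle\qquad\text{on the $x$-side},$$
$$Q_{2c-j}\oplus A_u\oplus\langle e_{c-j+1},\dots,e_c\rangle\qquad\text{on the $y$-side}.$$
The two formulas agree at the root. At the leaves they agree with the definition on $B$. For mirror bridges we exchange the two summands $V$.

**Proposition 5.2.** *For all vertices $\zeta,\zeta'$ of $Z$,*
$$C_3^{-1}d_Z(\zeta,\zeta')\le\rho(\Phi\zeta,\Phi\zeta')\le4\,d_Z(\zeta,\zeta').$$

Along an edge of $B$, the subspace $\Phi$ moves by $2$. Along an edge of a bridge it moves by at most $1+2+1$. This gives the upper bound.

Put $s=\rho(\Phi\zeta,\Phi\zeta')$. Let $j,j'$ be the heights of $\zeta,\zeta'$, the vertices of $B$ having height $0$. We first show:

(a) *if $j+j'\le s$, then $d_Z(\zeta,\zeta')\le(1+5C_2)s$.*

Descend from $\zeta,\zeta'$ to vertices $\eta,\eta'\in B$, in $j$ and $j'$ steps respectively. By the upper bound,
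$$\rho(\Phi\eta,\Phi\eta')\le s+4(j+j')\le5s.$$
By 4.6, $d_Z(\eta,\eta')\le5C_2s$, and (a) follows.

Suppose that $\zeta,\zeta'$ are not both non-leaf vertices of one bridge. Then their components in $W$ have dimensions $j,j'$ and meet in $0$. So $j+j'\le s$, and (a) applies.

Now let $\zeta,\zeta'$ be non-leaf vertices of one bridge, of height $c$, and let them be copies of $u,u'$. If they lie on the same side, then $d(u,u')\le2c\le k$, and 3.7(a) gives
$$d_Z(\zeta,\zeta')\le d(u,u')=\tfrac12\rho(u,u')\le s.$$

If they lie on opposite sides, the distance between their components in $W$ is $\min(j+j',\,2c-j-j')$. So either $j+j'\le s$, and (a) applies, or $2c-j-j'\le s$. In the latter case the path through the root has length at most $s$. ∎

**Theorem 5.3.** *For each prime power $q$ there are a constant $C$, a sequence of $3$-regular expanders $Z_i$, and maps $\zeta\mapsto P_\zeta$ from $Z_i$ to $M_{n_i}(\mathbb F_q)$, such that $n_i\le C\log|Z_i|$ and*
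$$C^{-1}d(\zeta,\zeta')\le\operatorname{rk}(P_\zeta-P_{\zeta'})\le C\,d(\zeta,\zeta').$$

Replace each vertex of $Z$ by a cycle whose length is the degree of that vertex, and attach one old edge to each vertex of the cycle. We obtain a $3$-regular graph $Z'$ with a projection $\pi:Z'\to Z$. For $\zeta\ne\zeta'$, the distance $d(\zeta,\zeta')$ is comparable to $d_Z(\pi\zeta,\pi\zeta')+1$, with constants depending only on $q$.

A set $U\subset Z'$ splits at most $|\partial U|$ of the cycles. Completing these cycles changes $|U|$ and $|\partial U|$ by $O(|\partial U|)$ and produces the inverse image of a subset of $Z$. By 4.5, the graphs $Z'$, for $k\to\infty$, form a sequence of expanders.

Choose distinct lines $\ell_\zeta$, for $\zeta\in Z'$, in an auxiliary space of dimension $O(m)$. Put $\Phi'(\zeta)=\Phi(\pi\zeta)\oplus\ell_\zeta$. For $\zeta\ne\zeta'$,
$$\rho(\Phi'\zeta,\Phi'\zeta')=\rho(\Phi\pi\zeta,\Phi\pi\zeta')+2.$$
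By 5.2 this is comparable to $d(\zeta,\zeta')$. The ambient dimension is $O(m)$, and $|Z'|\ge q^{2m}$. The theorem now follows from 1.3. ∎

This proves 0.1(a). The order of $n_i$ cannot be improved. Nonzero distances in $M_n(\mathbb F_q)$ lie between $1$ and $n$, so an embedding of distortion $C$ forces $n\ge C^{-1}\operatorname{diam}Z_i$. The diameter of a $3$-regular graph is at least a constant times the logarithm of its size.

**Corollary 5.4.** *Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $Z_i$ be the graphs of 5.3 for $q=p$. There are a constant $C$ and maps $\phi_i:Z_i\to\mathcal B_{n_i}(F)$, with $n_i\le C\log|Z_i|$, such that*
$$C^{-1}d(\zeta,\zeta')\le d(\phi_i\zeta,\phi_i\zeta')^2\le C\,d(\zeta,\zeta').$$

Apply 1.4 to the map $\Phi'$ constructed in 5.3. ∎

This proves 0.1(b). The mean of $d(\phi_i\zeta,\phi_i\zeta')^2$ over edges is bounded, while its mean over all pairs is at least a constant times $n_i$. So the Poincaré inequalities for expanders with values in $\mathcal B_n(\mathbb Q_p)$ cannot be made uniform in $n$, even for $3$-regular graphs and fixed $p$.

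## 6. Characteristic zero

**Proposition 6.1.** *Let $Y$ be a connected $\Delta$-regular graph with second largest eigenvalue $\mu$, and put $\lambda=1-\mu/\Delta$. Let $(A_y)_{y\in Y}$ be subspaces of $\mathbb F^n$, where $\mathbb F$ has characteristic zero. Then*
$$\operatorname*{mean}_{y,y'\in Y}\ \rho(A_y,A_{y'})\ \le\ \frac2\lambda\ \operatorname*{mean}_{y\sim y'}\ \rho(A_y,A_{y'}).$$

The subspaces are defined over a finitely generated field, so we may assume that $\mathbb F=\mathbb C$. Let $\mathcal H$ be the Hadamard manifold of positive definite Hermitian forms on $\mathbb C^n$. The squared distance between two forms is the sum of the squared logarithms of their relative eigenvalues.

Let $(h_y)$ be points of $\mathcal H$ with barycentre $b$, and put $\xi_y=\exp_b^{-1}(h_y)$. Then $\sum\xi_y=0$ and $|\xi_y|=d(b,h_y)$. Nonpositive curvature gives $|\xi_y-\xi_{y'}|\le d(h_y,h_{y'})$. By the triangle inequality and the definition of $\lambda$,

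(a) $\qquad\displaystyle\operatorname*{mean}_{y,y'}d(h_y,h_{y'})^2\le4\operatorname*{mean}_y|\xi_y|^2\le\frac2\lambda\operatorname*{mean}_{y\sim y'}d(h_y,h_{y'})^2.$

For a subspace $A$ and $s\ge0$, put
$$h_A^s(w)=|w|^2+e^s\operatorname{dist}(w,A)^2.$$
Given $A$ and $B$, choose a basis adapted to both. Up to factors bounded independently of $s$, the form $h^s_A$ is the diagonal form with coefficient $1$ on the basis vectors in $A$ and $e^s$ on the others. The same holds for $B$. Hence
$$d(h_A^s,h_B^s)=s\sqrt{\rho(A,B)}+O(1).$$
Apply (a) with $h_y=h^s_{A_y}$, divide by $s^2$, and let $s\to\infty$. ∎

**Corollary 6.2.** *The rank metrics over a field $\mathbb F$ coarsely contain a sequence of expanders if and only if $\mathbb F$ has positive characteristic. In particular, the spaces $M_n(\mathbb F_p)$, $n\ge1$, do not embed coarsely in the rank metrics over any field of characteristic zero.*

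In characteristic $p$, use 5.3 with $q=p$.

In characteristic zero, replace each matrix $P$ by its graph in $\mathbb F^n\oplus\mathbb F^n$. The $\rho$-distance between the graphs of $P$ and $Q$ is $2\operatorname{rk}(P-Q)$. Suppose that a sequence of expanders embeds coarsely. By 6.1 and 1.2(a), the mean distance between the images of two vertices is bounded. So at least half of all pairs have images at bounded distance, and these pairs are then at bounded distance in the graph. This is impossible for graphs of fixed degree and unbounded size.

For the last assertion, compose a hypothetical coarse embedding with the maps of 5.3. ∎
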